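\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,theorem}

{\theorembodyfont{\slshape}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem{cor}[thm]{Corollary}
  \newtheorem{lem}[thm]{Lemma}
  \newtheorem{prop}[thm]{Proposition}}
{\theorembodyfont{\rmfamily}
  \newtheorem{rem}[thm]{Remark}}

\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill}$\Box$\par\vspace{1ex}}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
  {\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bf}}
\makeatother

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ff}{{\rm F}_4}
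\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\PSp}{{\rm PSp}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Ker}{{\rm Ker}\,}
\newcommand{\To}{\;\longrightarrow\;}

\title{Variation of local systems on Fano surfaces\\ and the groups $\Ff(p^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An unramified cyclic cover of a curve of genus two gives rise to a variation of rank one local systems on the surfaces of lines of certain cubic threefolds. We show that the cohomology of this variation has monodromy of type $\Ff$. We determine the $p$-adic closure of the monodromy group for every prime $p\geq5$ not dividing the degree of the cover. As an application, we realize the exceptional simple groups $\Ff(p^n)$, $n=3,4,5,6,9,12$, regularly over $\QQ(t)$, for all primes $p\geq 5$ in explicit congruence classes.
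\end{abstract}

\section*{Introduction}

Regular realizations of groups of Lie type over $\QQ(t)$ are usually obtained by reducing a local system modulo a prime. To reach a group over $\FF_{p^n}$, one needs a local system which is defined over $\QQ$, although its traces generate a number field with a prime of degree $n$. These two requirements are hard to reconcile. In constructions by rigidity or middle convolution, the irrational traces come from eigenvalues of the local monodromy. The branch cycle argument then forces all conjugates of these eigenvalues to occur, and the rank grows with $n$, see \cite{MM}, \cite{DR}.

Dettweiler and Wewers \cite{DW} proposed to reach groups of small rank through the cohomology of more general variations of local systems. In this way they realized $\PSL_2(p^2)$ for $p\not\equiv1,4,16\bmod 21$. We follow their proposal, with surfaces in place of the punctured sphere, and obtain an exceptional group over much larger fields.

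\vspace{2ex}
\noindent{\bf Theorem:} {\sl Let $p\geq5$ be a prime. The simple group $\Ff(p^n)$ is the Galois group of a regular extension of $\QQ(t)$ in each of the following cases:
\[\begin{array}{ll}
 n=3,  & p\not\equiv 0,\pm1 \bmod 7 \quad\text{or}\quad p\not\equiv\pm1\bmod 9;\\
 n=4,  & p\equiv\pm2\bmod 5;\\
 n=5,  & p\not\equiv 0,\pm1\bmod 11;\\
 n=6,  & p\equiv\pm2,\pm10\bmod 21;\\
 n=9,  & p\not\equiv 0,\pm1,\pm7,\pm8\bmod 19;\\
 n=12, & p \text{ satisfies the conditions for $n=3$ and for $n=4$.}
\end{array}\]}

This is a consequence of a general criterion, Theorem \ref{mainthm}. Suppose that the Jacobian of some curve of genus two over $\QQ$ contains the group scheme $\mu_N$, with $N\geq3$. Then $\Ff(p^n)$ is regular over $\QQ(t)$ for every $p\geq5$ prime to $N$, where $n$ is the order of $p$ in $(\ZZ/N)^\times/\pm1$. The same holds for the corresponding $p$-adic group.

The published realizations of infinite series of exceptional groups over $\QQ$ that we know of all concern prime fields. Guralnick, L\"ubeck and Yu \cite{GLY} realized $\Ff(p)$ for $p\geq5$; the case $N=3$ of our criterion recovers this. For ${\rm E}_8(p)$ see \cite{Yun}, \cite{GM}, and for older results see \cite{MM}. In rank one, Demeio and Gvirtz-Chen \cite{DG} have enlarged the set of primes known for $\PSL_2(p^2)$. Modular forms give $\PSL_2(p^n)$ for every $n$ and a positive density of primes \cite{DiW}, but these realizations are not regular.

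\vspace{2ex}
In our construction the roots of unity come from an {\sl unramified} cover, so the branch cycle argument does not see them. Mestre \cite{Mestre} used isogenies of elliptic curves in a similar way for $\PSL_2(p^2)$. The exceptional group comes from the Fano surface of lines on a cubic threefold. Kr\"amer \cite{Kr} discovered that this surface has Tannaka group ${\rm E}_6$. Kr\"amer, Litt and Maculan \cite{KLM} then proved that its cohomology, twisted by a character of sufficiently large order, has monodromy ${\rm E}_6$ in versal families. They also found an example with monodromy $\Ff$.

We take from these authors the local systems and the upper bound for their monodromy. Their lower bound does not apply here, because we need characters of small order and a base which is rational over $\QQ$. We use a three-parameter family of cubics with an involution, of the type studied in \cite{CMZ}, in which a curve of genus two stays fixed. The lower bound comes from the nodal members of this family. Their vanishing cohomology is a local system of rank six with symplectic monodromy (\S\ref{net} and \S\ref{cubics}). This forces the monodromy of the whole family to be $\Ff$, first in the Zariski topology (\S\ref{mono}) and then $p$-adically (\S\ref{etale}). In \S\ref{examples} we supply the curves of genus two.

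The method leaves out $p=2,3$, and it cannot be expected to reach all exponents $n$, see Remark \ref{limitrem}.

%---------------------------------------------------------------

\section{A variation on a net of curves}\label{net}

We fix our notation and determine the monodromy of a local system of rank six. It will reappear in \S\ref{mono} as a space of vanishing cycles.

\subsection{}\label{notation}

Let $H$ be a curve of genus two over $\QQ$, given by an equation $w^2=h(s_0,s_1)$. Here $h$ is a binary sextic form without multiple roots. Let $J$ be the Jacobian of $H$ and let $N\geq3$. We assume that $J$ contains $\mu_N$. By duality, there is then an isogeny
\[
     J'\To J
\]
over $\QQ$ whose kernel is the constant group $\ZZ/N$.

Until the end of \S\ref{mono} we work with complex points and singular cohomology. Let $k$ be an algebraically closed field whose characteristic does not divide $2N$, and let $\chi:\ZZ/N\to k^\times$ be an injective character. The cover $J'\to J$ and the character $\chi$ define a local system $\LL=\LL_\chi$ on $J$, of rank one and of order $N$. We have $(-1)^*\LL\cong\LL^{-1}$. The pullback of $\LL$ to a variety with a given map to $J$ is also denoted by $\LL$. This applies to $H$, embedded in $J$, and to $\Sym^2H$, with the map $a+b\mapsto[a+b-K_H]$. The pullback of $\LL$ from $\Sym^2H$ to $H\times H$ is $\LL\boxtimes\LL$.

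\subsection{}

Let $P$ be the projective plane with coordinates $y=(y_0,y_1,y_2)$. Set $Q=y_0y_2-y_1^2$. The conic $Q=0$, which we also call $Q$, is parameterized by
\[
     v(s)=(s_0^2,\,s_0s_1,\,s_1^2).
\]
The roots of $h$ give six points on $Q$. We call the $15$ lines joining two of them the {\sl chords}, and we let $U\subset P$ be the complement of $Q$ and the chords.

A line in $P$ meets $Q$ in a divisor of degree two. This identifies the dual plane $P^\vee$ with $\Sym^2\PP^1$. So the double cover $s:H\to\PP^1$ induces a finite map of degree four,
\[
     \pi:\Sym^2H\To P^\vee.
\]
For $y\in P$, let $m_y\subset P^\vee$ be the pencil of lines through $y$, and set $C_y=\pi^{-1}(m_y)$. The total space $I=\{(z,y)\mid z\in C_y\}$ is a $\PP^1$-bundle over $\Sym^2H$.

\begin{lem}\label{netlem}
For $y\in U$, the curve $C_y$ is smooth and connected of genus four, and $\LL$ is nontrivial on it. If $y$ is a general point of a component of $P-U$, then the only singularity of $C_y$ is one node.
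\end{lem}

\proof The curve $C_y$ is singular at $z=a+b$ if and only if the image of $d\pi$ at $z$ is tangent to $m_y$. Note that $m_{v(s)}=\{s+s'\mid s'\in\PP^1\}$ is the tangent line at $2s$ to the diagonal of $\Sym^2\PP^1$.

If $s(a)\neq s(b)$, then $\pi$ is locally the product of two copies of $H\to\PP^1$. If $a=b$ is not a Weierstrass point, then $\pi$ is \'etale at $z$. If $a\neq b$ and $s(a)=s(b)$, then $\pi$ is locally the map $\PP^1\times\PP^1\to\Sym^2\PP^1$. If $a=b$ is a Weierstrass point, then $\pi$ has the local form $(e_1,e_2)\mapsto(e_1^2-2e_2,\,e_2^2)$. Hence $d\pi$ vanishes only at sums of two distinct Weierstrass points, and wherever it has rank one, its image is tangent to some $m_{v(s)}$. So $C_y$ is smooth for $y\in U$.

For a general point $y$ of a chord, $C_y$ has one singular point, with local equation $\alpha t^2+\beta t'^2+\cdots=0$ and $\alpha\beta\neq0$. For a general point $y=v(s)$ of $Q$, it is the union of $a+H$ and $\bar a+H$, where $a,\bar a$ lie over $s$. These two curves meet transversally in one point.

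The divisor $C_y$ is ample. By the Lefschetz theorem it is connected, and $\LL$ is nontrivial on it. Finally, a general $m_y$ meets the diagonal twice and each of the six branch lines once. The Hurwitz formula gives $2g-2=-8+2+12$. \Endproof

\subsection{}

By the lemma, the spaces $H^1(C_y,\LL)$ form a local system $\W=\W_\chi$ of rank six on $U$. We write $W$ for its fibre.

\begin{prop}\label{Wprop}
\begin{enumerate}
\item[(i)] The local system $\W$ is irreducible.
\item[(ii)] We have $\W_\chi\cong\W_{\chi'}$ if and only if $\chi'=\chi^{\pm1}$.
\item[(iii)] The monodromy group of $\W$ is generated by transvections and preserves a symplectic form.
\end{enumerate}
\end{prop}

\proof We first show that $H^0(U,\W)=0$. By the Leray spectral sequence this group equals $H^1(I_U,\LL)$, where $I_U$ is the part of $I$ over $U$. The divisor $I-I_U$ has one component over $Q$, birational to $H\times H$, and one component over each chord, birational to $\Sym^2H$. On each of them $\LL$ is generically nontrivial. By the Gysin sequence, $H^1(I_U,\LL)$ is therefore a quotient of
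\[
   H^1(I,\LL)\;=\;H^1(\Sym^2H,\LL)\;\subset\;H^1(H\times H,\LL\boxtimes\LL)\;=\;0.
\]
The dual of $\W_\chi$ is $\W_{\chi^{-1}}$. Hence $\W$ has neither a trivial subobject nor a trivial quotient.

We now use the Radon transform, in the manner of Katz \cite{Katz}. It induces an equivalence between the categories of perverse sheaves on $P^\vee$ and on $P$, both taken modulo constant sheaves (\cite{Bry}, \S5). This follows formally from the inversion formula and holds for any field of coefficients.

Set $\mathcal K_\chi=\pi_*\LL[2]$. As $\pi$ is finite, this is the intermediate extension of a local system of rank four. The pullback of this local system to a dense open subset of $\PP^1\times\PP^1$ is $\mathcal D\boxtimes\mathcal D$, where $\mathcal D=s_*\LL$. Since $\LL\not\cong\LL^{-1}$ on $H$, the local system $\mathcal D$ is irreducible. So $\mathcal K_\chi$ is simple and not constant. Its Radon transform restricts to $\W[2]$ on $U$. Hence $\W$ has at most one nontrivial composition factor. Together with the first paragraph, this proves (i).

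If $\W_\chi\cong\W_{\chi'}$, then the equivalence gives $\mathcal K_\chi\cong\mathcal K_{\chi'}$. The sheaf $\mathcal K_\chi$ determines $\mathcal D$, and the pullback of $\mathcal D$ to $H$ is generically $\LL\oplus\LL^{-1}$. So $\chi'=\chi^{\pm1}$. Conversely, the hyperelliptic involution acts on every $C_y$ and induces $-1$ on $J$. It yields $\W_\chi\cong\W_{\chi^{-1}}$. This proves (ii) and shows that $\W$ is self-dual.

The group $\pi_1(U)$ is generated by loops around the components of $P-U$. By Lemma \ref{netlem} and the Picard--Lefschetz formula, each loop acts trivially or as a transvection. An orthogonal group in characteristic $\neq2$ contains no transvection, so the self-duality is symplectic. \Endproof

\begin{cor}\label{Wcor}
\begin{enumerate}
\item[(i)] If $k=\CC$, the monodromy group of $\W$ is Zariski dense in $\Sp(W)$.
\item[(ii)] If $k$ has characteristic $p\geq5$, it is conjugate to $\Sp_6(p^n)$, where $n$ is the order of $p$ in $(\ZZ/N)^\times/\pm1$.
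\end{enumerate}
\end{cor}

\proof In characteristic zero, an irreducible subalgebra of $\mathfrak{sp}(W)$ generated by elements of rank one is all of $\mathfrak{sp}(W)$, see \cite{WeilI}, 5.11. This gives (i).

In characteristic $p\geq 5$, a finite irreducible subgroup of $\GL_6(k)$ generated by transvections is conjugate to $\SL_6(q)$, ${\rm SU}_6(q)$ or $\Sp_6(q)$, for some power $q$ of $p$, see \cite{ZS}. Our group is symplectic, and then $\FF_q$ is the field generated by its traces. The twist of $\W_\chi$ by the $j$th power of the Frobenius automorphism of $k$ is $\W_{\chi^{p^j}}$. By Proposition \ref{Wprop} (ii), this power fixes all traces if and only if $p^j\equiv\pm1\bmod N$. Hence $q=p^n$. \Endproof

%---------------------------------------------------------------

\section{A family of cubic threefolds}\label{cubics}

We attach to $H$ a family of cubic threefolds whose Fano surfaces map to $J$. The curves $C_y$ turn out to be the double curves of the degenerate Fano surfaces.

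\subsection{}

Let $\AA$ be the space of cubic forms $f(y)$ with $f(v(s))=-h(s)$. Two such forms differ by $Q\ell$, with $\ell$ linear. So $\AA$ is an affine space of dimension three over $\QQ$. For $f\in\AA$, let $X_f\subset\PP^4$ be the cubic threefold
\begin{equation}\label{cubiceq}
      y_0x_0^2+2y_1x_0x_1+y_2x_1^2+f(y)\;=\;0.
\end{equation}
It has the involution $\iota(x,y)=(-x,y)$. Writing $s\cdot x=s_0x_0+s_1x_1$, the equation takes the following form for $y=t\,v(s)$:
\begin{equation}\label{coneeq}
      t\,\bigl((s\cdot x)^2-t^2h(s)\bigr)\;=\;0.
\end{equation}
Let $\Delta\subset\AA$ be the set of $f$ such that $X_f$ is singular, and set $S=\AA-\Delta$.

\begin{lem}\label{disclem}
The set $\Delta$ is an irreducible surface. It has a smooth dense open subset $B$ with the following property. For $f\in B$, the only singularity of $X_f$ is a node $(0,y)$, and $f\mapsto y$ identifies $B$ with an open subset of $U$.
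\end{lem}

\proof Let $(x,y)$ be a singular point of $X_f$. The derivatives with respect to $y$ show that $y\neq0$. Suppose that $x\neq0$. The derivatives with respect to $x$ then show that $y=t\,v(s)$ and $s\cdot x=0$. Differentiating \eqref{coneeq} with respect to $s$, we find that $s$ is a multiple root of $h$, a contradiction. So the singular points of $X_f$ are the points $(0,y)$, where $y$ is a singular point of the plane cubic $f=0$. Such a point $y$ does not lie on $Q$, again because $h$ has no multiple root. Hence $(0,y)$ is a node of $X_f$ if and only if $y$ is a node of the plane cubic.

For $y\notin Q$, the linear map $\ell\mapsto d(Q\ell)(y)$ is bijective. Thus exactly one $f\in\AA$ is singular at $y$, and we obtain a surjective morphism $P-Q\to\Delta$. A line contained in $f=0$ is a chord. So if $f$ is singular at $y\in U$, then $f$ is irreducible and has no other singular point. The morphism is therefore birational, and it is an immersion at a general point $y$. The kernel of its differential is the kernel of the Hessian of $f$ at $y$, in an affine chart. So the singularity at a general $y$ is a node. \Endproof

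\subsection{}\label{fano}

Let $\F\to S\cup B$ be the family of the Fano schemes $F_f$ of lines on $X_f$. We recall some facts from \cite{CG}; see also \cite{Huy}, Chapter 5.

The family is smooth at every line which avoids the singular points. For $f\in S$, the surface $F_f$ is connected, has Euler characteristic $27$, and its canonical class is the Pl\"ucker class. For $f\in B$, the lines through the node form a smooth curve $C\subset F_f$ of genus four. It is the transversal intersection of a smooth quadric and a cubic in $\PP^3$. The normalization of $F_f$ is $\Sym^2C$, and the preimage of $C$ consists of two disjoint copies of $C$.

\begin{lem}\label{locallem}
Near a point of $C$, the family $\F$ is given by $z_1z_2=t$, where $t$ is a local equation of $\Delta$ and $z_1,z_2$ are coordinates transversal to $C$. In particular, $\F$ is smooth.
\end{lem}

\proof Choose an affine chart and put its origin at the critical point of the equation near the node. The equation becomes $t+q_2+q_3=0$, where $q_i$ is a form of degree $i$ on $\CC^4$ and $q_2$ is nondegenerate. The critical value $t$ is a local equation of $\Delta$, since some $Q\ell$ does not vanish at the node.

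Let $\CC b_0$ be a line through the node. A nearby line has the form $a+\CC b$, with $[b]\in\PP^3$ and with $a$ in a fixed complement of $b_0$. It lies on the cubic if and only if
\[
   q_3(b)\;=\;q_2(b)+3q_3(a,b,b)\;=\;2q_2(a,b)+3q_3(a,a,b)\;=\;0
\]
and $q_2(a)+q_3(a)=-t$. The first three equations define a smooth threefold. It contains $C=\{a=0\}$, with normal space $b_0^\perp/\CC b_0$. The function $q_2(a)+q_3(a)$ vanishes to second order along $C$, and $q_2$ is nondegenerate on this normal space. Now apply the Morse lemma with parameters. \Endproof

\subsection{}

By \eqref{coneeq}, the formula $(x,t\,v(s))\mapsto(s,\,s\cdot x/t)$ defines a morphism
\[
      \kappa:\;X_f\cap\{Q(y)=0,\ y\neq0\}\To H.
\]
A line $l\subset X_f$ disjoint from $\{y=0\}$ meets $\{Q=0\}$ in a divisor of degree two. Its image under $\kappa$ is a point $\kappa(l)\in\Sym^2H$. Let $\gamma(l)$ be the image of $\kappa(l)$ in $J$.

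\begin{prop}\label{gammaprop}
\begin{enumerate}
\item[(i)] The map $\gamma$ extends to a morphism $\F\to J$ with $\gamma\circ\iota=-\gamma$. Over $S$ it is defined over $\QQ$.
\item[(ii)] Let $f\in B$, with node $(0,y)$. Then $\kappa$ induces an isomorphism $C\cong C_y$, compatible with the maps to $J$.
\end{enumerate}
\end{prop}

\proof Take $f\in B$ and a general line in $P$ through $y$. It meets $Q$ in points $v(s),v(s')$, which we scale such that $y=v(s)+v(s')$. Since $f$ is singular at $y$,
\[
    f(\alpha v(s)+\beta v(s'))\;=\;-(\alpha-\beta)^2(\alpha h(s)+\beta h(s')).
\]
Set $\xi=s\cdot x$ and $\xi'=s'\cdot x$. Over our line, equation \eqref{cubiceq} reads
\[
    \alpha\xi^2+\beta\xi'^2\;=\;(\alpha-\beta)^2(\alpha h(s)+\beta h(s')).
\]
So there are exactly four lines through the node which project onto our line, namely
\[
   (\xi,\xi')=(\alpha-\beta)(w,-w'),\qquad w^2=h(s),\quad w'^2=h(s').
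\]
They are disjoint from $\{y=0\}$. The map $\kappa$ sends them to the four points $(s,w)+(s',w')$ of $C_y$ over $s+s'$. Hence $\kappa$ is a birational map between the smooth curves $C$ and $C_y$.

In particular, $\gamma$ is defined on a nonempty open subset of the smooth connected variety $\F$. A rational map from a smooth variety to an abelian variety is a morphism. Moreover, $\kappa$ transforms $\iota$ into the hyperelliptic involution. Both assertions follow. \Endproof

After shrinking $B$, we may assume that (ii) is an isomorphism of families over $B$.

%---------------------------------------------------------------

\section{The monodromy}\label{mono}

In this section $k=\CC$. We regard $\gamma^*\LL$ as a variation of local systems on the surfaces $F_f$, and we show that its cohomology has monodromy of type $\Ff$.

\subsection{}

Let $\V$ be the local system on $S$ with fibres $H^2(F_f,\LL)$. Let $T$ be the complement of $B$ in a tubular neighbourhood of $B$. We choose a base point in $T$ and write $F$ for the Fano surface and $V$ for the fibre of $\V$ at this point. Let
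\[
       \Gamma_0\;\subset\;\Gamma\;\subset\;\GL(V)
\]
be the images of $\pi_1(T)$ and $\pi_1(S)$. Let $u\in\Gamma_0$ be the image of a small loop around $B$, and set $\nu=u-1$.

The element $u$ is central in $\Gamma_0$. Its conjugates generate $\Gamma$, because $\AA$ is simply connected and $\Delta$ is irreducible. The map $\pi_1(T)\to\pi_1(B)\to\pi_1(U)$ is surjective, and we use it to let $\pi_1(T)$ act on $W$.

\begin{prop}\label{PLprop}
\begin{enumerate}
\item[(i)] We have $H^i(F,\LL^{\pm1})=0$ for $i\neq2$, and $\dim V=27$.
\item[(ii)] We have $\nu^2=0$. As a representation of $\pi_1(T)$,
\[
      V/\Ker\nu\;\cong\;W\otimes\epsilon,
\]
where $\epsilon$ is a character of order at most two.
\end{enumerate}
\end{prop}

\proof Let $F_0$ be the nearby singular fibre, with double curve $C\cong C_y$. By Lemma \ref{netlem}, $\LL$ is nontrivial on $C$, so $H^2(C,\LL)=0$. It is then also nontrivial on the normalization $\Sym^2C$ of $F_0$. Its pullback to $C\times C$ is the exterior square $\mathcal M\boxtimes\mathcal M$ of a nontrivial local system $\mathcal M$, and this has cohomology only in degree two. The exact sequence
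\[
    H^2(C,\LL)\To H^3(F_0,\LL)\To H^3(\Sym^2C,\LL)
\]
now shows that $H^3(F_0,\LL)=0$.

By Lemma \ref{locallem}, $F_0$ is obtained from $F$ by collapsing the fibres of a circle bundle over $C$. In particular, $\LL$ is nontrivial on $F$. An ordering of the two branches of $F_0$ along $C$ orients these circles. Let $\epsilon$ be the character by which $\pi_1(B)$ permutes the two branches. The Leray spectral sequence of $F\to F_0$ gives an exact sequence of representations of $\pi_1(T)$,
\[
   H^2(F_0,\LL)\To V\stackrel{c}{\To}W\otimes\epsilon\To H^3(F_0,\LL)
   \To H^3(F,\LL)\To 0.
\]
Hence $c$ is surjective and $H^3(F,\LL)=0$. The same holds for $\LL^{-1}$, and (i) follows by Poincar\'e duality.

The loop around $B$ acts trivially on $H^2(F_0,\LL)$ and on $W\otimes\epsilon$. So ${\rm Im}\,\nu\subset\Ker c\subset\Ker\nu$. If $\nu$ were zero, then $\Gamma$ would be trivial, and so would be $W\otimes\epsilon$. This contradicts Proposition \ref{Wprop}. Thus $\Ker\nu/\Ker c$ is a proper subrepresentation of the irreducible representation $W\otimes\epsilon$, and $\Ker\nu=\Ker c$. \Endproof

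\subsection{}

Let $G$ be the Zariski closure of $\Gamma$. It is connected, being generated by unipotent elements. It is semisimple by Deligne's theorem (\cite{HodgeII}, 4.2), because $\V$ is a direct summand of the cohomology of the smooth projective family $\F\times_JJ'$ over $S$.

The next proposition is the upper bound of \cite{KLM}, which rests on \cite{Kr}, \cite{LS} and \cite{JKLM}. We recall the argument to make clear that it needs no assumption on the order of $\LL$ or on the family.

\begin{prop}\label{E6prop}
The group $G$ is contained in a simply connected group of type ${\rm E}_6$ which acts irreducibly on $V$.
\end{prop}

\proof We may take the base point to be general. Embed $F$ in its Albanese variety $A$, and set $\Theta=F-F\subset A$. Let $\delta_F$ and $\delta_\Theta$ be the intersection complexes. Under convolution, and modulo perverse sheaves of Euler characteristic zero, $\delta_F$ generates a semisimple Tannakian category \cite{KW}. By \cite{Kr}, Theorem 2, the derived group of the identity component of its Tannaka group is ${\rm E}_6$. The object $\delta_F$ corresponds to a representation of dimension $27$, and the direct summand $\delta_\Theta$ of $\delta_F*\delta_{-F}$ corresponds to the adjoint representation.

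The local system $\LL$ extends to $A$ by the homomorphism $A\to J$ induced by $\gamma$. Consider a convolution product of copies of $\delta_F$ and $\delta_{-F}$. By Proposition \ref{PLprop} (i) and the K\"unneth formula, its cohomology with coefficients twisted by $\LL$ is concentrated in degree zero. The same is then true for each direct summand, and for summands of Euler characteristic zero this cohomology vanishes. Therefore $H^0(A,-\otimes\LL)$ is a fibre functor. So
\[
     \mathfrak e\;:=\;H^0(A,\delta_\Theta\otimes\LL)\;\subset\;{\rm End}(V)
\]
is the Lie algebra of a group $E\subset\GL(V)$ of type ${\rm E}_6$.

Now apply the decomposition theorem to the difference map from $\F\times_S\F$ to the relative Albanese variety. The intersection complex of the relative theta divisor is a direct summand of the direct image. Hence $\mathfrak e$ is the fibre of a local subsystem of ${\rm End}(\V)$ on a dense open subset of $S$. It follows that $\Gamma$ lies in the normalizer $\CC^\times\cdot E$ of $E$. Since $\Gamma$ is generated by unipotent elements, it lies in $E$. \Endproof

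\begin{lem}\label{fixedlem}
The group $G$ fixes a nonzero vector of $V$.
\end{lem}

\proof Let $Z\subset\PP^1\times P$ be the curve defined by
\[
     f(y)=0,\qquad y_0x_0^2+2y_1x_0x_1+y_2x_1^2=0.
\]
It is a double cover of the smooth plane cubic, branched at its six points on $Q$. So it is smooth and connected of genus four. We embed $Z$ in $F$ by sending $(x,y)$ to the line through $(x,0)$ and $(0,y)$. The pullbacks of $\OO(1)$ from $\PP^1$ and from $P$ have degrees $3$ and $6$, so $Z$ has Pl\"ucker degree $9$. The adjunction formula gives $Z^2=6-9=-3$.

All these lines are fixed by $\iota$. So $\gamma$ maps the total space of the curves $Z$ over $S$ into $J[2]$, hence to a single point, and $\LL$ is trivial on it. The curves $Z$ therefore have classes in $\V$ and in $\V^\vee$, which are global sections. Their pairing is $Z^2\neq0$. \Endproof

\subsection{}

We can now determine $G$.

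\begin{thm}\label{F4thm}
The group $G$ is simple of type $\Ff$.
\end{thm}

\proof Let $\g\subset\mathfrak e$ be the Lie algebra of $G$. It contains $\nu=\log u$. A nonzero element of $\mathfrak e$ with square zero on $V$ is a root vector \cite{Law}. Complete $\nu$ to a subalgebra $\mathfrak{sl}_2\subset\g$. Its centralizer in $\mathfrak e$ has type ${\rm A}_5$. Identifying the vector spaces $W$ and $V/\Ker\nu$, we have the standard decompositions
\[
   \mathfrak e=\mathfrak{sl}_2\oplus\mathfrak{sl}(W)\oplus(\CC^2\otimes\Lambda^3W),
   \qquad V=(\CC^2\otimes W)\oplus\Lambda^2W^\vee.
\]
The centralizer of $\nu$ in $\g$ is the sum of $\g\cap\mathfrak{sl}(W)$ and of weight spaces of positive weight for $\mathfrak{sl}_2$. The latter act as zero on $V/\Ker\nu$. This centralizer contains the Lie algebra of the Zariski closure of $\Gamma_0$, which acts on $V/\Ker\nu$ as $\mathfrak{sp}(W)$, by Proposition \ref{PLprop} and Corollary \ref{Wcor}. Hence
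\[
      \mathfrak{sl}_2\oplus\mathfrak{sp}(W)\;\subset\;\g.
\]

Up to scalars, the only vector of $V$ killed by this subalgebra is the symplectic form $\omega\in\Lambda^2W^\vee$. By Lemma \ref{fixedlem}, $\g$ kills $\omega$. The annihilator of $\omega$ in $\mathfrak e$ is
\[
     \mathfrak f_4\;=\;\mathfrak{sl}_2\oplus\mathfrak{sp}(W)\oplus(\CC^2\otimes\Lambda^3_0W),
\]
where $\Lambda^3_0W$ is the kernel of the contraction with $\omega$. The last summand is irreducible under the first two. So $\g$ is either $\mathfrak f_4$ or $\mathfrak{sl}_2\oplus\mathfrak{sp}(W)$. In the second case $u$ would lie in a proper closed normal subgroup of $G$. This is impossible, since the conjugates of $u$ generate $\Gamma$. \Endproof

%---------------------------------------------------------------

\section{Galois representations}\label{etale}

We pass to \'etale cohomology and prove the criterion announced in the introduction. The main point is to show that the $p$-adic closure of $\Gamma$ is a maximal compact subgroup for {\sl every} $p\geq5$ prime to $N$.

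\subsection{}

Let $p\geq5$ be a prime and $q=p^n$. We say that a profinite group $\Pi$ has property $(*)$ if it contains an element $u$ such that
\begin{itemize}
\item $u$ generates a pro-$p$ group, and the conjugates of $u$ generate $\Pi$ topologically;
\item $\PSp_6(q)$ is involved in the centralizer of $u$, i.e.\ it is a continuous quotient of a closed subgroup of this centralizer.
\end{itemize}
This property passes to quotients of $\Pi$ by closed normal pro-$p$ subgroups.

\begin{lem}\label{finitelem}
Let $M$ be a connected reductive group of semisimple rank at most four over a subfield $\FF_{q'}$ of $\FF_q$. If a subgroup $\Pi\subset M(\FF_{q'})$ has property $(*)$, then $q'=q$ and $M$ has type $\Ff$ or ${\rm C}_4$.
\end{lem}

\proof Clearly $u\neq1$. By the Borel--Tits theorem, the centralizer of $u$ lies in a parabolic subgroup over $\FF_{q'}$ whose unipotent radical contains $u$. Its Levi quotient $M_1$ has semisimple rank at most three, and $\PSp_6(q)$ is involved in $M_1(\FF_{q'})$.

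The order of $\PSp_6(q)$ is divisible by $q^9$. The $p$-part of the order of $M_1(\FF_{q'})$ is $q'^r$, where $r$ is the number of positive roots. We have $r\leq9$, with equality only for the types ${\rm B}_3$ and ${\rm C}_3$. So $q'=q$, and $M_1$ has one of these types. Type ${\rm B}_3$ is impossible, because $\Omega_7(q)$ and $\PSp_6(q)$ are nonisomorphic simple groups of the same order.

Thus $M$ has type $\Ff$, ${\rm C}_4$ or ${\rm C}_3{\rm A}_1$. In the last case, $u$ lies in the normal subgroup of type ${\rm A}_1$. Then so does $\Pi$, and its order is not divisible by $q^9$. \Endproof

Let $K$ be the unramified extension of $\QQ_p$ of degree $n$, and $\OO$ its ring of integers.

\begin{prop}\label{compactprop}
Let $G_K$ be a simple group of type $\Ff$ over $K$. A compact subgroup $\Pi\subset G_K(K)$ with property $(*)$ is a maximal compact subgroup, isomorphic to $\Ff(\OO)$.
\end{prop}

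\proof Every group of type $\Ff$ over $K$ is split and simply connected. So $\Pi$ lies in a maximal parahoric subgroup \cite{Tits}. This is an extension of a group $M(\FF_q)$ by a pro-$p$ group, where $M$ has type $\Ff$, ${\rm C}_3{\rm A}_1$, ${\rm A}_2{\rm A}_2$, ${\rm A}_3{\rm A}_1$ or ${\rm B}_4$. By Lemma \ref{finitelem} the type is $\Ff$. We may therefore assume that $\Pi\subset\Ff(\OO)$.

We claim that the image $\bar\Pi$ of $\Pi$ in $\Ff(q)$ is the whole group. For $p\geq5$, every maximal subgroup of $\Ff(q)$ is of one of the following kinds, see \cite{CST}:
\begin{enumerate}
\item[(a)] a parabolic subgroup;
\item[(b)] a group $\Ff(q')$ over a proper subfield;
\item[(c)] the group of rational points of a proper reductive subgroup, whose group of components has order prime to $p$ and whose identity component is not of type ${\rm C}_4$;
\item[(d)] $3^3{:}\SL_3(3)$, or an almost simple group whose socle is some $\PSL_2(r)$.
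\end{enumerate}
The groups in (d) do not involve $\PSp_6(q)$. Lemma \ref{finitelem} shows that $\bar\Pi$ lies in none of the others. In case (a) we apply it to the Levi quotient. In case (c) we apply it to the identity component, which contains $\bar\Pi$ because $\bar\Pi$ is generated by $p$-elements. This proves the claim.

We finish with Serre's lifting argument (\cite{Serre}, IV.3.4). Let $e$ be a conjugate under $\Ff(\OO)$ of an integral long root vector. It has square zero in the representation of dimension $26$. Choose $g\in\Pi$ with $g\equiv1+e\bmod p$. Since $p\geq5$, we have $g^p\equiv1+pe\bmod{p^2}$. The reductions of these elements $e$ generate the simple Lie algebra $\mathfrak f_4(\FF_q)$ additively. So $\Pi$ surjects onto $\Ff(\OO/p^2)$. Taking $p$th powers, we see by induction that it surjects onto every $\Ff(\OO/p^j)$. \Endproof

\subsection{}

\begin{thm}\label{mainthm}
Suppose that the Jacobian of a curve of genus two over $\QQ$ contains $\mu_N$, with $N\geq3$. Let $p\geq5$ be a prime not dividing $N$, and let $n$ be the order of $p$ in $(\ZZ/N)^\times/\pm1$. Then $\Ff(\OO)$ and $\Ff(p^n)$ are Galois groups of regular extensions of $\QQ(t)$.
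\end{thm}

\proof Let $\phi:Y\to S$ be the restriction of $\F\times_JJ'$ to $S$. It is smooth, projective and defined over $\QQ$. The translations by $\ZZ/N\subset J'(\QQ)$ and the involution $(\iota,-1)$ generate a dihedral group $D_N$, which acts on $Y$ over $\QQ$.

Let $\zeta$ be a primitive $N$th root of unity. We have $K=\QQ_p(\zeta+\zeta^{-1})$, so the representation of $D_N$ induced from $\chi$ has a model $R$ over $K$. Hence
\[
      \V_K\;:=\;{\rm Hom}_{D_N}(R,\;R^2\phi_*K)
\]
is an \'etale local system on the $\QQ$-variety $S$. It corresponds to a continuous representation $\rho:\pi_1(S)\to\GL_{27}(K)$.

Fix an isomorphism $\bar K\cong\CC$. By the comparison theorem and Frobenius reciprocity, the analytification of $\V_K\otimes\bar K$ is $\V$. So the image $\Pi$ of the geometric fundamental group is the $p$-adic closure of $\Gamma$. By Theorem \ref{F4thm}, its Zariski closure $G_K$ has type $\Ff$.

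The group $\Pi$ has property $(*)$ with respect to the unipotent element $u$ of \S\ref{mono}. Indeed, the closure of $\Gamma_0$ centralizes $u$ and acts continuously on $V/\Ker\nu\cong W\otimes\epsilon$. It preserves the lattice in $W$ given by cohomology with coefficients in $\OO[\zeta]$. Modulo $p$, the groups $H^0(C_y,\LL)$ and $H^2(C_y,\LL)$ vanish. So the reduction of this lattice is the local system $\W$ in characteristic $p$. By Corollary \ref{Wcor} (ii), its projective monodromy group is $\PSp_6(q)$.

By Proposition \ref{compactprop}, $\Pi\cong\Ff(\OO)$ is a maximal compact subgroup of $G_K(K)$. The image of $\rho$ normalizes $G_K$. A group of type $\Ff$ has trivial center and no outer automorphisms. So conjugation defines a continuous homomorphism
\[
      \lambda:\pi_1(S)\To G_K(K)
\]
which agrees with $\rho$ on the geometric fundamental group. Its image is compact and contains $\Pi$. It is therefore equal to $\Pi$.

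Finally, choose a sufficiently general line $\AA^1\subset\AA$ defined over $\QQ$. By the Lefschetz theorem, the geometric fundamental group of $\AA^1\cap S$ surjects onto that of $S$. The restriction of $\lambda$ to $\pi_1(\AA^1\cap S)$ thus has arithmetic and geometric image $\Pi$. It defines a regular extension of $\QQ(t)$ with group $\Ff(\OO)$, and $\Ff(p^n)$ is a quotient of this group. \Endproof

%---------------------------------------------------------------

\section{Examples}\label{examples}

Let us call $N$ {\sl admissible} if the Jacobian of some curve of genus two over $\QQ$ contains $\mu_N$. Divisors of admissible numbers are admissible. For each $N$ we need only one curve, not a family.

\subsection{}

\begin{prop}\label{admprop}
The numbers $11$, $19$, $35$, $45$ and $63$ are admissible.
\end{prop}

\proof The modular curve $X_0(23)$ has genus two. The Shimura subgroup of its Jacobian is $\mu_{11}$, see \cite{Mazur}, II.11. It corresponds to the unramified cover $X_1(23)\to X_0(23)$.

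For $N=19$ we start with the Jacobian $J_1$ of the genus two curve $X_1(13)$, see \cite{Ogg}, \cite{MT}. It has good reduction outside $13$. A diamond operator $\tau$ of order three is defined over $\QQ$ and satisfies $\tau^2+\tau+1=0$ on $J_1$. The differences of the six rational cusps generate a subgroup $\Sigma_1\cong\ZZ/19$. An Atkin--Lehner involution maps it to the subgroup $\Sigma_2$ generated by the differences of the other six cusps, which are defined over $\QQ(\zeta_{13})$. This involution conjugates $\tau$ to $\tau^{-1}$. So $\tau$ has different eigenvalues on $\Sigma_1$ and $\Sigma_2$, and $\Sigma=\Sigma_1\oplus\Sigma_2$ is a Galois stable subgroup of order $19^2$.

The group $\Sigma$ is isotropic for the Weil pairing, because $\QQ(\zeta_{13})$ contains no primitive $19$th root of unity. Hence $A=J_1/\Sigma$ is principally polarized over $\QQ$, and it contains
\[
     J_1[19]/\Sigma\;\cong\;{\rm Hom}(\Sigma,\mu_{19})\;\supset\;
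     {\rm Hom}(\Sigma/\Sigma_2,\mu_{19})\;\cong\;\mu_{19}.
\]
A principally polarized abelian surface over $\QQ$ is the Jacobian of a curve over $\QQ$, unless it is geometrically a product of two polarized elliptic curves. Suppose that $A$ is such a product. Then $\tau$, which preserves the polarization, preserves both factors. Being defined over $\QQ$, it acts on their tangent spaces by the two primitive third roots of unity. So the factors are defined over $\QQ(\sqrt{-3})$ and are conjugate, and $A$ is a Weil restriction from this field. But then $A$ has bad reduction at $3$, a contradiction.

Now let $(N_1,N_2)$ be $(5,7)$, $(5,9)$ or $(7,9)$. In the proof of \cite{HLP}, Theorem 1, Howe, Lepr\'evost and Poonen construct elliptic curves $E_1,E_2$ over $\QQ$ with rational points $P_i$ of order $N_i$ and with $E_1[2]\cong E_2[2]$ as Galois modules. The curve $E_i'=E_i/\langle P_i\rangle$ contains $\mu_{N_i}$. Since $N_i$ is odd, we still have an isomorphism $\psi:E_1'[2]\cong E_2'[2]$.

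The curves $E_1'$ and $E_2'$ are not isomorphic over $\bar\QQ$. Indeed, $E_1'$ has a rational isogeny of degree $5$ or $7$, so its $j$-invariant is not $0$ or $1728$. If $E_2'$ were a quadratic twist of $E_1'$, then $E_1'$ would have a rational cyclic isogeny of degree $35$, $45$ or $63$. No such isogeny exists, by the theorem of Mazur and Kenku \cite{Kenku}. By \cite{HLP}, Proposition 3, the quotient of $E_1'\times E_2'$ by the graph of $\psi$ is therefore the Jacobian of a curve over $\QQ$. It contains $\mu_{N_1N_2}$. \Endproof

\subsection{}

The theorem stated in the introduction follows from Theorem \ref{mainthm} and Proposition \ref{admprop}. We use the following admissible numbers.
\[
\begin{array}{c|cccccc}
  n & 3 & 4 & 5 & 6 & 9 & 12\\ \hline
  N & 7,\ 9 & 15 & 11 & 21 & 19 & 35,\ 45
\end{array}
\]
In each case $(\ZZ/N)^\times/\pm1$ is cyclic of order $n$. For $p\geq 5$, the congruence condition in the theorem says precisely that $p$ is prime to $N$ and generates this group, for one of the listed values of $N$. For instance, $\Ff(5^3)$, $\Ff(7^4)$, $\Ff(5^5)$, $\Ff(11^6)$, $\Ff(5^9)$ and $\Ff(7^{12})$ are regular over $\QQ(t)$. By Hilbert's irreducibility theorem, each group in the theorem is the Galois group of infinitely many linearly disjoint extensions of $\QQ$.

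\begin{rem}\label{limitrem}
We do not claim that Proposition \ref{admprop} is complete, and Theorem \ref{mainthm} applies to every further admissible number. However, if $N$ is admissible, then the abelian surface $J'$ of \S\ref{notation} has a rational point of order $N$. So the torsion conjecture predicts that there are only finitely many admissible numbers. A regular realization of $\Ff(p^n)$ for all $n$ would then require a different idea.
\end{rem}

%---------------------------------------------------------------

\begin{thebibliography}{99}
\small

\bibitem{Bry} J.-L. Brylinski. Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques. {\sl Ast\'erisque} 140--141, 1986.

\bibitem{CMZ} S. Casalaina-Martin, L. Marquand and Z. Zhang. The moduli space of cubic threefolds with a non-Eckardt type involution via intermediate Jacobians. {\sl Int. Math. Res. Not.}, 2023.

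\bibitem{CG} C.H. Clemens and P.A. Griffiths. The intermediate Jacobian of the cubic threefold. {\sl Ann. of Math.} 95, 1972.

\bibitem{CST} D.A. Craven, D.I. Stewart and A.R. Thomas. The maximal subgroups of the exceptional groups $F_4(p^n)$, $E_6(p^n)$ and ${}^2E_6(p^n)$ and related almost simple groups. {\sl Invent. Math.} 234, 2023.

\bibitem{HodgeII} P. Deligne. Th\'eorie de Hodge II. {\sl Publ. Math. IHES} 40, 1971.

\bibitem{WeilI} P. Deligne. La conjecture de Weil I. {\sl Publ. Math. IHES} 43, 1974.

\bibitem{DG} J. Demeio and D. Gvirtz-Chen. Galois realisations of $\PSL_2(\FF_{p^2})$ via non-unirational Hilbert irreducibility. arXiv:2512.23615.

\bibitem{DR} M. Dettweiler and S. Reiter. An algorithm of Katz and its application to the inverse Galois problem. {\sl J. Symbolic Comput.} 30, 2000.

\bibitem{DW} M. Dettweiler and S. Wewers. Variation of local systems and parabolic cohomology. {\sl Israel J. Math.} 156, 2006.

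\bibitem{DiW} L. Dieulefait and G. Wiese. On modular forms and the inverse Galois problem. {\sl Trans. Amer. Math. Soc.} 363, 2011.

\bibitem{GLY} R. Guralnick, F. L\"ubeck and J. Yu. Rational rigidity for $F_4(p)$. {\sl Adv. Math.} 302, 2016.

\bibitem{GM} R. Guralnick and G. Malle. Rational rigidity for $E_8(p)$. {\sl Compos. Math.} 150, 2014.

\bibitem{HLP} E.W. Howe, F. Lepr\'evost and B. Poonen. Large torsion subgroups of split Jacobians of curves of genus two or three. {\sl Forum Math.} 12, 2000.

\bibitem{Huy} D. Huybrechts. {\sl The Geometry of Cubic Hypersurfaces}. Cambridge Univ. Press, 2023.

\bibitem{JKLM} A. Javanpeykar, T. Kr\"amer, C. Lehn and M. Maculan. The monodromy of families of subvarieties on abelian varieties. {\sl Duke Math. J.} 174, 2025.

\bibitem{Katz} N.M. Katz. {\sl Moments, Monodromy, and Perversity}. Princeton Univ. Press, 2005.

\bibitem{Kenku} M.A. Kenku. On the number of $\QQ$-isomorphism classes of elliptic curves in each $\QQ$-isogeny class. {\sl J. Number Theory} 15, 1982.

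\bibitem{Kr} T. Kr\"amer. Cubic threefolds, Fano surfaces and the monodromy of the Gauss map. {\sl Manuscripta Math.} 149, 2016.

\bibitem{KLM} T. Kr\"amer, D. Litt and M. Maculan. $E_6$-local systems from cubic threefolds. arXiv:2604.20970.

\bibitem{KW} T. Kr\"amer and R. Weissauer. Vanishing theorems for constructible sheaves on abelian varieties. {\sl J. Algebraic Geom.} 24, 2015.

\bibitem{LS} B. Lawrence and W. Sawin. The Shafarevich conjecture for hypersurfaces in abelian varieties. {\sl Ann. of Math.} 202, 2025.

\bibitem{Law} R. Lawther. Jordan block sizes of unipotent elements in exceptional algebraic groups. {\sl Comm. Algebra} 23, 1995.

\bibitem{MM} G. Malle and B.H. Matzat. {\sl Inverse Galois Theory}. Second edition, Springer, 2018.

\bibitem{Mazur} B. Mazur. Modular curves and the Eisenstein ideal. {\sl Publ. Math. IHES} 47, 1977.

\bibitem{MT} B. Mazur and J. Tate. Points of order 13 on elliptic curves. {\sl Invent. Math.} 22, 1973.

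\bibitem{Mestre} J.-F. Mestre. Courbes hyperelliptiques \`a multiplications r\'eelles. {\sl C. R. Acad. Sci. Paris} 307, 1988.

\bibitem{Ogg} A.P. Ogg. Rational points on certain elliptic modular curves. {\sl Proc. Sympos. Pure Math.} 24, 1973.

\bibitem{Serre} J.-P. Serre. {\sl Abelian $l$-adic Representations and Elliptic Curves}. Benjamin, 1968.

\bibitem{Tits} J. Tits. Reductive groups over local fields. {\sl Proc. Sympos. Pure Math.} 33, 1979.

\bibitem{Yun} Z. Yun. Motives with exceptional Galois groups and the inverse Galois problem. {\sl Invent. Math.} 196, 2014.

\bibitem{ZS} A.E. Zalesskii and V.N. Serezhkin. Linear groups generated by transvections. {\sl Math. USSR Izv.} 10, 1976.

\end{thebibliography}

\end{document}
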